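\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{braket}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proofbody}{\par\noindent\ignorespaces}{\qed\par\medskip}

\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Entanglement and the Four Subspace Problem:\\ The Asymptotic Classification of Four-Party Stabilizer States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Four parties share many copies of one pure state and want many copies of another, using local operations and classical communication. The states are asymptotically equivalent if the conversion can be done in both directions with vanishing error and no loss of rate. Under this equivalence, Bell pairs and the GHZ state generate all three-party stabilizer states. We determine the equivalence classes of all four-party stabilizer states of qubits, or of qudits of any fixed prime dimension. The stabilizer group is a vector space, and the elements that act trivially on a given party form a subspace of it. We prove that two states are asymptotically equivalent if and only if these configurations of four subspaces are isomorphic. If the configurations differ and the one-party entropies agree, the fidelity of every separable operation decays exponentially, in both directions. The classification identifies a minimal reversible entanglement generating set for four-party stabilizer states. This set is infinite, and no finite set of pure states, stabilizer or not, can replace it. The proof uses entropies of tree networks to detect the discrete summands of the configuration, and entropic sumset inequalities to detect its cross-ratios.
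\end{abstract}

\allowdisplaybreaks
\emergencystretch=3em

\section{Introduction}\label{sec:intro}

Taking many copies simplifies the classification of entanglement. Single copies of two-party pure states fall into a continuum of classes, but in the limit of many copies each such state can be exchanged reversibly for Bell pairs by local operations and classical communication (LOCC)~\cite{BBPS}. Bennett, Popescu, Rohrlich, Smolin and Thapliyal~\cite{BPRST} asked for the corresponding classification with more parties, in the form of a \emph{minimal reversible entanglement generating set} (MREGS), a smallest set of states from which all others can be made reversibly. The known results for general states are mostly negative. States with equal entropies can be inequivalent~\cite{LPSW}, Bell pairs and the GHZ state do not generate all three-party states~\cite{AVC}, and two recent preprints show that no finite set generates all three-qubit states~\cite{NoFinite,Currencies}.

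Stabilizer states, the states of stabilizer codes and of measurement-based computation, behave better. With two parties they consist of Bell pairs~\cite{Fattal}, and with three they consist of Bell pairs and GHZ states~\cite{BFG,LooiGriffiths}. Bravyi, Fattal and Gottesman~\cite{BFG} asked whether a finite list also exists for four parties. Englbrecht, Kraft and Kraus~\cite{EKK} showed that it does not when a single copy must be converted exactly by local unitaries. This does not decide the asymptotic problem, since the two-party case shows that infinitely many exact classes can merge into one. To our knowledge, it was not known whether four-party stabilizer states have a finite MREGS. We solve the asymptotic problem for these states: we find all equivalence classes and an MREGS, which is infinite.

\subsection{Stabilizer groups as subspace configurations}

Up to phases, the stabilizer group of a state of $p$-dimensional qudits is a vector space $S$ over $\Fp$. Let $K_i\subseteq S$ consist of the elements that act trivially on party $i$. We call $(S;K_1,K_2,K_3,K_4)$ the \emph{configuration} of the state. The entropy of a set of parties is determined by dimensions of intersections of the $K_i$, so the configuration determines all entropies.

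Configurations of four subspaces were classified by Gelfand and Ponomarev~\cite{GP}. Each is a direct sum of indecomposables, which are of two kinds:
\begin{enumerate}
\item \emph{discrete} indecomposables, whose normal forms are paths and do not depend on the field;
\item \emph{cross-ratio} indecomposables, in which the four subspaces are the kernels of $a$, $b$, $a+b$ and $a+Mb$, for a matrix $M$ that is determined up to similarity.
\end{enumerate}
Both kinds are infinite in number, while four parties have only seven independent entropies. We show that the multiplicity of every indecomposable is conserved by reversible conversions, and that these multiplicities determine the equivalence class.

\subsection{From three parties to perfect tensors}

Three subspaces have finitely many indecomposables, in agreement with the finite list of~\cite{BFG}. The cross-ratio first appears with four parties, in the states
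\begin{equation}\label{eq:perfect}
\ket{\psi_M}=\frac1{|A|}\sum_{a,b\in A}\ket{a,\ b,\ a+b,\ a+Mb},
\end{equation}
where $A$ is a finite abelian group and $M$ and $M-1$ are automorphisms of $A$. These are \emph{perfect tensors}: any two parties are maximally mixed. Hence the spectra of the reduced states, and all measures of correlation between two parties, do not depend on $M$. The cross-ratio is known to label such states under single-copy Clifford operations~\cite{Pahari}, and polynomial invariants distinguish perfect tensors under exact local unitaries~\cite{Rather}. An asymptotic converse must allow much more: arbitrary local operations on many copies at once, unlimited classical communication, and error.

\subsection{Main result and techniques}

The main result (Theorem~\ref{thm:main}) states that four-party stabilizer states are asymptotically equivalent exactly when their configurations are isomorphic. Sufficiency follows from an exact identity that removes the phases of the stabilizer group (Lemma~\ref{lem:normal}). Necessity has three steps.
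\begin{enumerate}
\item \emph{From protocols to overlaps.} A separable operation with non-negligible fidelity yields four local contractions that map one state to a vector having non-negligible overlap with the other (Theorem~\ref{thm:sep}). The exponent of the best overlap is a distance on stabilizer states.
\item \emph{Discrete summands.} Gluing a state to its mirror image at most doubles this distance. Repeated gluing builds tree networks whose entropies count the discrete summands (Theorem~\ref{thm:path}).
\item \emph{Cross-ratio summands.} For perfect tensors, a positivity argument replaces the four contractions by four matchings between Pauli operators. Sumset inequalities then show that $|\ker f(M)|$ is nearly conserved for every polynomial $f$ (Theorem~\ref{thm:cross}).
\end{enumerate}

\emph{Consequences.} The code states of the indecomposable configurations, one for each dual pair, form an MREGS (Corollary~\ref{cor:mregs}). No finite set of pure states reversibly generates the stabilizer states of four or more parties (Corollary~\ref{cor:infinite}).

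\subsection{Connection to earlier techniques}

The gluing in the second step is the canonical purification of~\cite{DuttaFaulkner}. In the third step we use three-party marginals to constrain the action of a local map on Pauli operators. This idea comes from the exact arguments of~\cite{Rains,VDM}, and our way of making it robust resembles the replacement of a function by a dual function in higher-order Fourier analysis~\cite{Manners}. Sun~\cite{Sun} showed that the cross-ratio of the classical code in~\eqref{eq:perfect} affects a distributed computation capacity although no entropy detects it, with converses based on sumset inequalities. We use the same entropy inequalities, together with Tao's entropic Balog--Szemer\'edi--Gowers argument~\cite{Tao10} and his rules for dilates~\cite{Tao25}, which we apply to endomorphisms in place of scalars.

\section{Problem Statement}\label{sec:model}

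We define asymptotic equivalence, stabilizer states and their configurations. Logarithms are to base $2$. A state is a unit vector shared by the parties, and $\dim\chi$ denotes the dimension of the space containing $\chi$.

\subsection{Asymptotic equivalence}

A \emph{resource} is a finite formal product $\Psi=\bigotimes_j\psi_j^{\otimes x_j}$ of states with real exponents $x_j\geq0$. At block length $n$ it provides $\Psi_n=\bigotimes_j\psi_j^{\otimes\lfloor nx_j\rfloor}$. Its entropies are the sums of those of the $\psi_j$ with weights $x_j$.

A channel is \emph{separable} if it has Kraus operators that are tensor products over the parties. Every LOCC protocol is separable. Let $F(\alpha\to\beta)$ be the supremum of $\bra\beta\mathcal E(\ket\alpha\!\bra\alpha)\ket\beta$ over separable channels $\mathcal E$. We write $\Psi\to\Phi$ if
\[
F(\chi_n\otimes\Psi_n\to\Phi_n)\longrightarrow1\quad\text{for some states $\chi_n$ with }\log\dim\chi_n=o(n).
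\]
The assisting states $\chi_n$ model sublinear quantum communication, as in~\cite{BPRST}. The resources are \emph{asymptotically equivalent}, written $\Psi\approx\Phi$, if $\Psi\to\Phi$ and $\Phi\to\Psi$. This relation is transitive, and is preserved by tensor products and by scaling all exponents. A set of states \emph{reversibly generates} $\psi$ if $\psi$ is equivalent to a resource made of its members.

Our conversions use only local unitaries, discarding, and assisting states of bounded dimension. The classification is therefore unchanged if separable channels are replaced by LOCC.

The converses are expressed through the \emph{overlap distance}
\begin{equation}\label{eq:delta}
\delta(\alpha,\beta)=-\log\max\Big|\bra\beta\bigotimes_iU_i\ket\alpha\Big|,
\end{equation}
where $U_i$ ranges over the \emph{contractions}, the maps of operator norm at most $1$, from the space of party $i$ in $\alpha$ to its space in $\beta$. We use this definition for any number of parties.

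\subsection{Stabilizer states}

Let party $i$ hold $\mathbb C^{A_i}$, where $A_i$ is a finite abelian group of order $d_i$ with character group $\widehat A_i$. Its \emph{Pauli operators} are $W_{(x,\xi)}\ket a=\xi(a)\ket{a+x}$, labeled by $G_i=A_i\times\widehat A_i$. They form an orthogonal basis of the operators on $\mathbb C^{A_i}$, each with $\|W\|_2^2=d_i$. For $s=(s_i)\in\prod_iG_i$ put $W_s=\bigotimes_iW_{s_i}$. A state $\psi$ is a \emph{stabilizer state} if the group $S=\{s:W_s\psi\text{ is a multiple of }\psi\}$ has the largest possible order, $\prod_id_i$.

We use two standard facts~\cite{Gottesman,Hostens,Fattal}. First, with phases $\epsilon(s)$ defined by $\epsilon(s)W_s\psi=\psi$,
\begin{equation}\label{eq:proj}
\ket\psi\!\bra\psi=\frac1{|S|}\sum_{s\in S}\epsilon(s)W_s.
\end{equation}
Second, the reduced state on a set $J$ of parties is a multiple of a projector, with entropy
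\begin{equation}\label{eq:ent}
H_\psi(J)=\sum_{i\in J}\log d_i-\log|S_J|,\qquad S_J=\{s\in S:\ s_i=0\text{ for all }i\notin J\}.
\end{equation}

Except in Theorem~\ref{thm:cross} and the general facts used to prove it, a prime $p$ is fixed and each $A_i$ is a vector space over $\Fp$. Qubits are the case $p=2$. Then $G_i$ is a symplectic space, every symplectic map of $G_i$ is implemented by a Clifford unitary, and states with the same $S$ differ by a Pauli operator. After local Clifford unitaries and removal of unentangled qudits, every party is maximally mixed~\cite{BFG,EKK}, and we assume this throughout. Equivalently,
\begin{equation}\label{eq:full}
S_{\{i\}}=0\quad\text{and}\quad s\mapsto s_i\text{ maps $S$ onto $G_i$},\qquad\text{for every }i.
\end{equation}

\subsection{Quadruples and their multiplicities}\label{sec:quad}

A \emph{quadruple} $Y=(V;Y_1,\ldots,Y_4)$ is a finite-dimensional vector space with four subspaces. For quadruples $X$ and $Y$, the space $\Hom(X,Y)$ consists of the linear maps that send $X_i$ into $Y_i$ for every $i$. The configuration of $\psi$ is the quadruple $\cS(\psi)=(S;K_1,\ldots,K_4)$ with $K_i=\{s\in S:s_i=0\}$. Tensor products of states correspond to direct sums of configurations.

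By the Krull--Schmidt theorem, each indecomposable $Y$ has a well-defined multiplicity $m_Y(\psi)$ in $\cS(\psi)$. For a resource made of stabilizer states, put
\[
m_Y(\Psi)=\sum_jx_j\,m_Y(\psi_j).
\]

If $M$ and $M-I$ are invertible matrices, let $Q_M$ be the space of pairs $(a,b)$ together with the kernels of $a$, $b$, $a+b$ and $a+Mb$. Call $X$ a \emph{path quadruple} if it has a basis $v_1,\ldots,v_m$ with the following property: each $X_i$ is spanned by vectors of the forms $v_j$ and $v_j+v_{j+1}$ with pairwise disjoint supports, and each of the $m-1$ sums $v_j+v_{j+1}$ is a spanning vector for exactly one $i$. We need the following known facts.

\begin{proposition}[The four subspace problem]\label{prop:GP}\leavevmode
\begin{enumerate}
\item Every indecomposable quadruple over $\Fp$ is of one of two kinds. Either it is $Q_M$, where $M$ is the companion matrix of a power $g^e$ of a monic irreducible polynomial $g\neq t,t-1$, or it is a path quadruple from a list that does not depend on the field. We call the latter discrete.
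\item For each discrete $Y$ there are finitely many path quadruples $X$ and integers $c_X$ such that the multiplicity of $Y$ in any quadruple $Z$ equals $\sum_Xc_X\dim\Hom(X,Z)$.
\end{enumerate}
\end{proposition}

Part 1 is read from the normal forms of~\cite{GP}, which are reproduced in~\cite{EW}; see~\cite{Brenner,MZ} for arbitrary fields.

Part 2 is the Auslander--Reiten multiplicity formula~\cite{ARS}. We may extend scalars to the algebraic closure and regard quadruples as representations of the quiver $\widetilde D_4$. If $Y\to E$ is the minimal left almost split map and $Y'$ is its cokernel, the multiplicity of $Y$ in $Z$ is $\dim\Hom(Y,Z)-\dim\Hom(E,Z)+\dim\Hom(Y',Z)$. The indecomposables $Q_M$ fill whole components of the Auslander--Reiten quiver, its homogeneous tubes~\cite[Chapter~XIII]{SS}, so none is a summand of $E$ or $Y'$. Each summand is therefore a path quadruple or a simple representation at an outer vertex, and the latter has no nonzero map to $Z$.

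The \emph{code state} of a quadruple $Y$ is
\[
\ket Y\ \propto\ \sum_{v\in V}\ket{v+Y_1,\ v+Y_2,\ v+Y_3,\ v+Y_4},
\]
where party $i$ holds $\mathbb C^{V/Y_i}$. It is a stabilizer state, and it satisfies~\eqref{eq:full} when $Y$ is \emph{admissible}, meaning that any three of the $Y_i$ intersect in $0$. Every summand of a configuration is admissible. Up to relabeling of local bases, $\ket Y$ depends only on the isomorphism class of $Y$, and we have $\ket{Y\oplus Y'}=\ket Y\otimes\ket{Y'}$ and $\ket{Q_M}=\psi_M$.

\section{Main results: four-party stabilizer states}\label{sec:results}

We state the classification first, then the three bounds behind its converse, and finally the consequences for generating sets.

\subsection{The main theorem}

\begin{theorem}[Asymptotic classification]\label{thm:main}
Let $\Psi$ and $\Phi$ be resources made of four-party stabilizer states over $\Fp$. Then
\[
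\Psi\approx\Phi\quad\text{if and only if}\quad m_Y(\Psi)=m_Y(\Phi)\text{ for every indecomposable }Y.
\]
More precisely:
\begin{enumerate}
\item If all multiplicities agree, then $\Psi_n$ and $\Phi_n$ are related by local unitaries after each is tensored with a stabilizer state whose dimension is bounded independently of $n$.
\item If some multiplicity differs and the four one-party entropies agree, then there is $c>0$ such that, for all large $n$ and every state $\chi$,
\[
F(\chi\otimes\Psi_n\to\Phi_n)\leq2^{-cn}\dim\chi.
\]
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof_main}. The hypothesis of part 2 is symmetric, so neither resource can be converted into the other.

\subsection{From separable operations to overlaps}

For targets with maximally mixed parties, the overlap distance controls every separable operation.

\begin{theorem}[Fidelity bound]\label{thm:sep}
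Let $\alpha$ and $\beta$ be four-party states with local dimensions $d_i$ and $d_i'$. Suppose that every party of $\beta$ is maximally mixed, and that $d_i\leq2^\Delta d_i'$ for all $i$. For every state $\chi$,
\[
F(\chi\otimes\alpha\to\beta)\leq16\cdot2^{(2\Delta-\delta(\alpha,\beta))/3}\dim\chi.
\]
\end{theorem}

The proof is in Section~\ref{sec:proof_sep}. Averaging selects one good Kraus operator. Its local factors may have large singular values, but only on small subspaces, where a maximally mixed party has little weight.

\subsection{Discrete summands}

\begin{theorem}[Path invariants]\label{thm:path}
For every path quadruple $X$ there is a constant $C_X$ such that all four-party stabilizer states $\psi,\phi$ over $\Fp$ satisfy
\[
\big|\log|\Hom(X,\cS(\psi))|-\log|\Hom(X,\cS(\phi))|\big|\leq C_X\,\delta(\psi,\phi).
\]
\end{theorem}

The proof is in Section~\ref{sec:proof_path}. Up to signs, a map from $X$ to $\cS(\psi)$ is a sequence of stabilizer elements in which consecutive elements agree on a prescribed party and certain coordinates vanish. Such sequences are stabilizer elements of a tree network of copies of $\psi$ and its complex conjugate, and one entropy of the network counts them.

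\subsection{Cross-ratio summands}

The cross-ratio arises from following constraints around a cycle, so it requires an argument that goes beyond trees. For a nonzero polynomial $f(t)=\sum_jf_jt^j$ with nonnegative integer coefficients, put $w(f)=\sum_j(j+2)f_j$.

\begin{theorem}[Cross-ratio invariants]\label{thm:cross}
Let $\psi_M$ and $\psi_{M'}$ be states~\eqref{eq:perfect} over any finite abelian groups $A$ and $A'$, and let $\chi$ be a four-party stabilizer state. For every such $f$,
\[
\big|\log|\ker f(M)|-\log|\ker f(M')|\big|\leq70\,w(f)\,\delta(\chi\otimes\psi_M,\ \chi\otimes\psi_{M'}).
\]
\end{theorem}

The proof is in Section~\ref{sec:proof_cross}. A small distance produces a matching between the Pauli labels of the two states that is approximately closed under addition and under applying both cross-ratios at once. It is then approximately closed under every fixed polynomial in them. A polynomial with a much larger kernel on one side would force one label to be matched with many.

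\begin{example}[Two qubit perfect tensors]
Let $M$ and $M'$ be the companion matrices over $\F_2$ of $t^2+t+1$ and $t^3+t+1$. Both $\psi_M^{\otimes3n}$ and $\psi_{M'}^{\otimes2n}$ are perfect tensors with $6n$ qubits per party. For $f=t^2+t+1$ we have $w(f)=9$, and the kernels for these two states have $2^{6n}$ elements and one element. Their distance is therefore at least $n/105$. By Theorem~\ref{thm:sep}, a separable operation in either direction has fidelity at most $16\cdot2^{-n/315}$.
\end{example}

\subsection{Consequences for generating sets}

An admissible quadruple $Y$ identifies $V$ with a code $C\subseteq\prod_iV/Y_i$ that projects onto each coordinate and has no word of weight one. The dual code $C^\perp$ has the same two properties. With the kernels of its coordinate maps it forms an admissible quadruple $Y^\perp$. This duality is an involution that respects direct sums, so it preserves indecomposability. The stabilizer group of $\ket Y$ is $C\times C^\perp$, and hence $\cS(\ket Y)=Y\oplus Y^\perp$.

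Lemma~\ref{lem:normal} below gives $\psi\approx\bigotimes_Y\ket Y^{\otimes m_Y(\psi)/2}$. Theorem~\ref{thm:main} gives $\ket Y\approx\ket{Y^\perp}$ and shows that there are no further relations.

\begin{corollary}[The MREGS]\label{cor:mregs}
Choose one $Y$ from each dual pair $\{Y,Y^\perp\}$ of admissible indecomposable quadruples over $\Fp$. Every four-party stabilizer state over $\Fp$ is asymptotically equivalent to a product of powers of the chosen states $\ket Y$, with unique exponents. In particular, none of them can be omitted.
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
code & state & kind\\
\midrule
$(a,a,0,0)$ & Bell pair & discrete\\
$(a,a,a,0)$ & three-party GHZ state & discrete\\
$(a,a,a,a)$ & four-party GHZ state & discrete\\
$(a,b,a+b,a)$ & four-qudit cluster state & discrete\\
$(a,b,a+b,a+Mb)$ & perfect tensor $\psi_M$ & cross-ratio\\
\bottomrule
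\end{tabular}
\caption{Some members of the MREGS, up to permutations of the parties.}
\end{table}

\begin{corollary}[No finite generating set]\label{cor:infinite}
For every prime $p$ and every number of parties at least four, no finite set of pure states reversibly generates all stabilizer states over $\Fp$.
\end{corollary}

\begin{proof}
Suppose that $r$ states suffice. Take $r+1$ states $\psi_j$ of the form~\eqref{eq:perfect} from distinct irreducible polynomials, with any further parties holding nothing. The vectors of exponents that express them in the generators are linearly dependent. Separating the positive and negative coefficients of a dependence gives $\bigotimes_j\psi_j^{\otimes x_j}\approx\bigotimes_j\psi_j^{\otimes y_j}$ with $x\neq y$. The equivalence persists when the further parties are merged with party $4$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\section{Proofs for four-party stabilizer states}\label{sec:proofs}

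\subsection{The overlap distance}

Regard a stabilizer state $\alpha$ as a matrix whose columns are indexed by one party $b$ and whose rows are indexed by the others, and let $r$ be its rank. The \emph{double} of $\alpha$ at $b$ is the unit vector $\alpha^b=\sqrt r\,\alpha\alpha^\dagger$. Its parties are those other than $b$, together with a mirror copy of each.

\begin{lemma}[Properties of the distance]\label{lem:dist}
The following hold for any number of parties.
\begin{enumerate}
\item $\delta$ is symmetric and invariant under local unitaries. Moreover, $\delta(\alpha\otimes\gamma,\beta\otimes\gamma)\leq\delta(\alpha,\beta)$ and $\delta(\chi\otimes\alpha,\alpha)\leq\frac12\log\dim\chi$.
\item If $\beta$ is a stabilizer state, then $\delta(\alpha,\gamma)\leq\delta(\alpha,\beta)+\delta(\beta,\gamma)$.
\item If $\alpha,\beta$ are stabilizer states, then $|H_\alpha(J)-H_\beta(J)|\leq2\delta(\alpha,\beta)$ for every $J$.
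\item If $\alpha,\beta$ are stabilizer states, then $\delta(\alpha^b,\beta^b)\leq2\delta(\alpha,\beta)$ for every party $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part 1.} For symmetry, take adjoints. For the first inequality, act as the identity on $\gamma$. For the second, project $\chi$ onto a product basis vector of largest amplitude.

\emph{Part 2.} Let $U$ and $V$ be optimal products of contractions. By~\eqref{eq:proj}, $\bra\gamma V\ket\beta\bra\beta U\ket\alpha$ is an average of the numbers $\epsilon(s)\bra\gamma VW_sU\ket\alpha$, and each $VW_sU$ is a product of contractions.

\emph{Parts 3 and 4.} Write $\alpha$ and $\beta$ as matrices with columns indexed by $J$, of ranks $r$ and $r'$. Their nonzero singular values equal $r^{-1/2}$ and $r'^{-1/2}$. Let $U$ be the product of the optimal contractions outside $J$. The matrix $R=\beta^\dagger U\alpha$ has rank at most $\min(r,r')$ and operator norm at most $(rr')^{-1/2}$. The optimal overlap is the trace of $R$ times a contraction, so
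\[
2^{-\delta(\alpha,\beta)}\leq\|R\|_1\leq\frac{\min(r,r')}{\sqrt{rr'}}.
\]
This is part 3. For $J=\{b\}$, apply $U$ to the original parties and $\overline U$ to their mirror copies. The resulting overlap of the doubles is $\sqrt{rr'}\,\|R\|_2^2\geq\|R\|_1^2\geq2^{-2\delta(\alpha,\beta)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sep}}\label{sec:proof_sep}

\begin{proofbody}
\emph{Removing the assistance.} The maximally mixed state can be prepared locally. Since $\ket\chi\!\bra\chi\leq I$, using it in place of $\chi$ reduces the fidelity by a factor of at most $\dim\chi$. It therefore suffices to consider an unassisted separable channel, with product Kraus operators $K_m\neq0$ and fidelity $F=\sum_m|\bra\beta K_m\ket\alpha|^2>0$.

\emph{One Kraus operator.} Put $t_m=\tr(K_m^\dagger K_m)/\prod_id_i$. Both $\sum_mt_m$ and $\sum_m\|K_m\alpha\|^2$ equal $1$, so some $m$ satisfies
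\[
|\bra\beta K_m\ket\alpha|^2\geq\frac F2\big(t_m+\|K_m\alpha\|^2\big).
\]
Rescale this operator to $K=\bigotimes_iL_i$ with $\tr(L_i^\dagger L_i)=d_i$, and put $\gamma=|\bra\beta K\ket\alpha|$. The inequality is homogeneous, so
\[
\gamma\geq\sqrt{F/2}\geq F/2,\qquad\|K\alpha\|\leq\gamma\sqrt{2/F}.
\]

\emph{Truncation.} Let $h=2^{5+\Delta}/F$, and let $P_i$ project onto the eigenspaces of $L_iL_i^\dagger$ with eigenvalue above $h$. The rank of $P_i$ is at most $d_i/h$. Put $P=\bigotimes_i(I-P_i)$. Since the parties of $\beta$ are maximally mixed,
\[
\|(I-P)\beta\|^2\leq\sum_{i=1}^4\frac{d_i}{hd_i'}\leq\frac F8.
\]
Hence $|\bra\beta(I-P)K\ket\alpha|\leq\gamma/2$ and $|\bra\beta PK\ket\alpha|\geq\gamma/2$. Each $(I-P_i)L_i/\sqrt h$ is a contraction, so
\[
2^{-\delta(\alpha,\beta)}\geq\frac{\gamma}{2h^2}\geq\frac{F^3}{2^{12+2\Delta}}.
\]
Taking cube roots gives the bound.
\end{proofbody}

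\subsection{Proof of Theorem~\ref{thm:path}}\label{sec:proof_path}

\begin{proofbody}
\emph{Trees.} Consider finite trees $\cT$ with edges labeled by $1,2,3,4$, so that the edges at a vertex have distinct labels. A \emph{leg} is a pair $(u,i)$ such that no edge at the vertex $u$ has label $i$. To \emph{double} $\cT$ at this leg, take two copies of $\cT$ and join the two copies of $u$ by an edge labeled $i$.

A \emph{solution} on $\cT$ assigns an element $s^u\in S$ to every vertex, with $s^u_i=s^{u'}_i$ for each edge $uu'$ labeled $i$. Its value at the leg $(u,i)$ is $s^u_i$.

\emph{Network states.} Suppose that $\cT$ is obtained from one vertex by a sequence of doublings. The same sequence applied to $\psi$ gives a state $\psi_\cT$ whose parties are the legs. We claim that $\psi_\cT$ is a stabilizer state satisfying~\eqref{eq:full}, and that reading the values at the legs is a bijection from the solutions to its stabilizer group. Here a mirror copy inherits its Pauli labels by complex conjugation.

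For the induction step, let $\alpha$ have stabilizer group $S_\alpha$ satisfying~\eqref{eq:full}, and double it at $b$. Write $s^\circ$ for $s$ with the coordinate $b$ deleted. For $s\in S_\alpha$, the matrix $W_{s^\circ}\alpha W_{s_b}^\top$ is a multiple of $\alpha$. So if $s,s'\in S_\alpha$ and $s_b=s'_b$, then $W_{s^\circ}\alpha\alpha^\dagger W_{s'^\circ}^\dagger$ is a multiple of $\alpha\alpha^\dagger$. By~\eqref{eq:full}, there are $|S_\alpha|^2/d_b^2=\dim\alpha^b$ such pairs, and their labels $(s^\circ,s'^\circ)$ are distinct. They therefore form the whole stabilizer group of $\alpha^b$. This group projects onto each coordinate, which proves the claim.

\emph{Embedding the path.} Let $v_1,\ldots,v_m$ be the path basis of $X$, and let $i_j$ be the index for which $v_j+v_{j+1}$ is a spanning vector. Describe a linear map $h$ from $X$ to $S$ by the elements $s^j=(-1)^jh(v_j)$. Then $h\in\Hom(X,\cS(\psi))$ exactly when
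\begin{equation}\label{eq:pathcond}
s^j_{i_j}=s^{j+1}_{i_j}\ \text{ for }j<m,\qquad s^j_i=0\ \text{ whenever $v_j$ is a spanning vector of $X_i$}.
\end{equation}
Start with one vertex $u_1$. Given $u_j$, double the tree at $(u_j,i_j)$ if this is a leg, and in either case let $u_{j+1}$ be the neighbor of $u_j$ along the label $i_j$. Disjointness of supports gives $i_j\neq i_{j+1}$, so $u_1,\ldots,u_m$ is a path. The final tree $\cT$ uses at most $m-1$ doublings.

\emph{Imposing the zeros.} Define a set $P$ of legs as follows. Consider a condition $s^j_i=0$ in~\eqref{eq:pathcond}. By disjointness of supports, no edge of the path at $u_j$ has label $i$. If $(u_j,i)$ is a leg, put it in $P$. Otherwise an edge labeled $i$ attaches a branch to $u_j$, and we put all legs of that branch in $P$.

By~\eqref{eq:full}, an element of $S$ with three zero coordinates is zero. Working inward from the leaves, a solution that vanishes at all legs of a branch is zero at all vertices of the branch. This is compatible with $s^{u_j}$ exactly when $s^{u_j}_i=0$. In the remaining branches, each vertex contributes $|S|/d_i^2$ free choices, where $i$ labels its edge toward the path. Hence the number of solutions vanishing on $P$ is $|\Hom(X,\cS(\psi))|$ times these factors.

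\emph{Counting by an entropy.} Let $J$ be the set of legs outside $P$. Applying~\eqref{eq:ent} to $\psi_\cT$ and using $|S|=\prod_id_i$, we obtain
\[
\log|\Hom(X,\cS(\psi))|=\sum_{i=1}^4c_iH_\psi(\{i\})-H_{\psi_\cT}(J),
\]
where $\cT$, $J$ and the integers $c_i$ depend only on $X$. The same formula holds for $\phi$. Parts 3 and 4 of Lemma~\ref{lem:dist} give the theorem with $C_X=2\sum_i|c_i|+2^m$.
\end{proofbody}

\subsection{Proof of Theorem~\ref{thm:cross}}\label{sec:proof_cross}

Put $d=|A|$, $d'=|A'|$ and $D=dd'$. Let $G=A\times\widehat A$ and $G'=A'\times\widehat{A'}$. Define $T=M\oplus M^*$ on $G$, where $M^*$ is the dual automorphism, and define $T'$ on $G'$ in the same way. Let $\theta=T\oplus T'$ on $\Gamma=G\times G'$. A \emph{matching} is a subset of $\Gamma$ on which both projections, to $G$ and to $G'$, are injective. It has at most $\min(d^2,d'^2)\leq D$ elements.

The first lemma turns the overlap into a counting problem.

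\begin{lemma}[From contractions to matchings]\label{lem:match}
Let $\delta=\delta(\psi_M,\psi_{M'})$. There are matchings $E_1,\ldots,E_4\subseteq\Gamma$ such that at least $2^{-16\delta}D^2$ pairs $(z,y)$ satisfy
\begin{equation}\label{eq:good}
z\in E_1,\qquad y\in E_2,\qquad z+y\in E_3,\qquad z+\theta y\in E_4.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Joint state.} The state $\Theta=\psi_M\otimes\psi_{M'}$ has the form~\eqref{eq:perfect} over $A\times A'$, with automorphism $N=M\oplus M'$, and each party has Pauli labels $\Gamma$. Its stabilizer group is the product of the code with its dual, and all phases $\epsilon(s)$ equal $1$. Writing characters additively, the dual code is given by
\[
\xi_1+\xi_3+\xi_4=0,\qquad\xi_2+\xi_3+N^*\xi_4=0.
\]
With $\mu=N^*\xi_1$ and $\nu=-\xi_2$, these equations say
\[
(1-N^*)\xi_3=\mu+\nu,\qquad N^*(N^*-1)\xi_4=\mu+N^*\nu.
\]
Relabel the characters of the four parties by the automorphisms $N^*$, $-1$, $1-N^*$ and $N^*(N^*-1)$. These relabelings act separately on $G$ and $G'$, and the stabilizer group becomes $\{(z,y,z+y,z+\theta y):z,y\in\Gamma\}$.

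For an operator $\rho$ of one party, write $\hat\rho(z)=\tr(\rho W_z)$, using the new labels of that party. By~\eqref{eq:proj},
\begin{equation}\label{eq:Lambda}
\Lambda(\rho_1,\ldots,\rho_4):=D^2\bra\Theta\bigotimes_i\rho_i\ket\Theta=\frac1{D^2}\sum_{z,y\in\Gamma}\hat\rho_1(z)\hat\rho_2(y)\hat\rho_3(z+y)\hat\rho_4(z+\theta y).
\end{equation}

\emph{Contractions as states.} Let $U_i$ attain~\eqref{eq:delta}. Put $u_i=\sum_{a,a'}\bra{a'}U_i\ket a\,\ket{a,a'}$ and $\rho_i=\ket{u_i}\!\bra{u_i}/\sqrt D$. Then $\tr\rho_i\leq\min(d,d')/\sqrt D\leq1$. The amplitudes of $\Theta$ are real, so
\[
\Lambda(\rho_1,\ldots,\rho_4)=2^{-2\delta}.
\]
Call a nonnegative function on $G\times G'$ \emph{substochastic} if all its row sums and column sums are at most $1$. In the original labels, $\hat\rho_i(g,g')=\tr(U_i^\dagger W_{g'}U_iW_g^\top)/\sqrt D$. Orthogonality of the Pauli operators gives
\[
\sum_{g'}|\hat\rho_i(g,g')|^2=\frac{d'}D\|U_iW_g^\top U_i^\dagger\|_2^2\leq1,
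\]
because the matrix inside the norm is a contraction of rank at most $d$. The sums over $g$ are bounded in the same way. Thus $|\hat\rho_i|^2$ is substochastic, and the relabeling preserves this.

\emph{Replacing two of the states.} Define operators $\sigma$ and $\tau_1$ of party $1$ by requiring, for all $\rho$,
\[
\tr(\rho\sigma)=\Lambda(\rho,\rho_2,\rho_3,\rho_4),\qquad\tr(\rho\tau_1)=\Lambda(\rho,I,\rho_3,\rho_4).
\]
Since $0\leq\rho_2\leq I$, we have $0\leq\sigma\leq\tau_1$. Therefore
\[
\Lambda(\tau_1,\rho_2,\rho_3,\rho_4)=\tr(\tau_1\sigma)\geq\tr(\sigma^2)\geq(\tr\rho_1\sigma)^2=2^{-4\delta}.
\]
Take $\rho=W_z$ in the definition of $\tau_1$. Only the term of~\eqref{eq:Lambda} indexed by $(-z,0)$ survives, so
\[
|\hat\tau_1(z)|=|\hat\rho_3(-z)|\,|\hat\rho_4(-z)|.
\]
At $z=0$ this gives $\tr\tau_1\leq1$. By Cauchy--Schwarz along rows and columns, $|\hat\tau_1|$ is substochastic.

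Repeat the argument for party $2$, defining $\tau_2$ by $\tr(\rho\tau_2)=\Lambda(I,\rho,\rho_3,\rho_4)$ and using $0\leq\tau_1\leq I$. We obtain
\[
\Lambda(\tau_1,\tau_2,\rho_3,\rho_4)\geq2^{-8\delta},\qquad|\hat\tau_2(y)|=|\hat\rho_3(-y)|\,|\hat\rho_4(-\theta y)|.
\]
Since $\theta$ permutes rows and columns separately, $|\hat\tau_2|$ is substochastic too.

\emph{Matchings.} The four functions $q_1=|\hat\tau_1|$, $q_2=|\hat\tau_2|$, $q_3=|\hat\rho_3|^2$ and $q_4=|\hat\rho_4|^2$ are substochastic, so $\sum_{z,y}q_1(z)q_2(y)\leq D^2$. Take absolute values in~\eqref{eq:Lambda} and apply Cauchy--Schwarz with weights $q_1(z)q_2(y)$. This gives
\[
\sum_{z,y}q_1(z)q_2(y)q_3(z+y)q_4(z+\theta y)\geq2^{-16\delta}D^2.
\]
By the Birkhoff--von Neumann theorem, a substochastic function is a convex combination of indicators of matchings. The sum is linear in each $q_i$, so some four matchings attain at least this value.
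\end{proof}

We next use two inequalities for the Shannon entropy of random elements of an abelian group; proofs of both are in~\cite[Appendix~A]{Sun}, and see also~\cite{Tao10,Tao25}. The Ruzsa triangle inequality states that, if $R_3$ is independent of the pair $(R_1,R_2)$, then
\begin{equation}\label{eq:ruzsa}
H(R_1-R_2)+H(R_3)\leq H(R_1-R_3)+H(R_3-R_2).
\end{equation}
The Kaimanovich--Vershik inequality states that, if $R_1,R_2,R_3$ are independent, then
\begin{equation}\label{eq:kv}
H(R_1+R_2+R_3)+H(R_2)\leq H(R_1+R_2)+H(R_2+R_3).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
First let $\chi$ be trivial. Put $\delta=\delta(\psi_M,\psi_{M'})$, $L=\log D$ and $k=16\delta$. Write $\kappa=\log|\ker f(M)|$ and $\kappa'=\log|\ker f(M')|$.

\emph{Independent variables.} Let $(Z,Y)$ be uniform on the pairs~\eqref{eq:good}. Then $H(Z,Y)\geq2L-k$, and each of $Z$, $Y$, $Z+Y$ and $Z+\theta Y$ has entropy at most $L$. Given $(Z,Y)$, independently draw $Z'$ from the law of $Z$ given $Y$, and $Y'$ from the law of $Y$ given $Z$. The pairs $(Z',Y)$ and $(Z,Y')$ have the law of $(Z,Y)$, and
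\begin{equation}\label{eq:large}
H(Z'\mid Z,Y)\geq L-k,\qquad H(Y'\mid Z,Y)\geq L-k,\qquad H(Z,Y,Z',Y')\geq4L-3k.
\end{equation}
For $\eta\in\{1,\theta\}$, we have
\[
Z'+\eta Y'=(Z'+\eta Y)-(Z+\eta Y)+(Z+\eta Y').
\]
So $Z'+\eta Y'$ is a function of the triple on the right, of entropy at most $3L$. It is also a function of $(Z',Y')$, of entropy at most $2L$. The triple and the pair together determine $(Z,Y,Z',Y')$, and submodularity gives
\begin{equation}\label{eq:small}
H(Z'+\eta Y')\leq3L+2L-(4L-3k)=L+3k.
\end{equation}

\emph{Polynomials in $\theta$.} From now on $\widetilde H$ denotes entropy conditioned on $(Z,Y)$. Let $Y_0$ and $Y_1$ be further conditionally independent copies of $Y'$. For an endomorphism $\eta$ of $\Gamma$, define
\[
e(\eta)=\widetilde H(Y_0-\eta Y')-\widetilde H(Y').
\]
Apply~\eqref{eq:ruzsa} conditionally to $(Y_0,\eta Y',-Z')$. By~\eqref{eq:large} and~\eqref{eq:small},
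\[
e(1),\ e(\theta)\ \leq\ 2(L+3k)-2(L-k)=8k.
\]
For any endomorphisms $\eta$ and $\zeta$, we also have
\begin{equation}\label{eq:rules}
e(\theta\eta)\leq e(\theta)+e(\eta),\qquad e(\eta+\zeta)\leq e(\eta)+e(\zeta)+e(1).
\end{equation}
The first inequality is~\eqref{eq:ruzsa} for $(Y_0,\theta\eta Y',\theta Y_1)$, since $\theta$ is invertible. For the second, apply~\eqref{eq:ruzsa} to $(Y_0-\eta Y',\zeta Y',Y_1)$, and bound $\widetilde H(Y_0-\eta Y'-Y_1)$ by~\eqref{eq:kv} with $R_2=Y_0$. By~\eqref{eq:rules}, $e(\theta^j)\leq8k(j+1)$. Adding the monomials of $f$ one at a time gives
\begin{equation}\label{eq:upper}
e(f(\theta))\leq8k\,w(f).
\end{equation}

\emph{Kernels.} Write $f(\theta)Y'=(V,V')\in G\times G'$. An endomorphism of a finite abelian group and its dual have kernels of the same size, so $\log|\ker f(T)|=2\kappa$ and $\log|\ker f(T')|=2\kappa'$. Since $V$ lies in the image of $f(T)$,
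\[
\widetilde H(V)\leq2\log d-2\kappa.
\]
Since $Y'$ lies in the matching $E_2$, its $G'$-component determines it, and so
\[
\widetilde H(V')\geq\widetilde H(Y')-2\kappa'\geq L-k-2\kappa'.
\]
Given $V$, the difference $Y_0-(V,V')$ determines the $G$-component of $Y_0$, hence $Y_0\in E_2$, and hence $V'$. Therefore
\[
\widetilde H(Y_0-f(\theta)Y')\geq\widetilde H(Y_0,V'\mid V)\geq\widetilde H(Y_0)+\widetilde H(V')-\widetilde H(V),
\]
which gives
\[
e(f(\theta))\geq2(\kappa-\kappa')-k-\log(d/d').
\]
Part 3 of Lemma~\ref{lem:dist} gives $|\log(d/d')|\leq2\delta$. With~\eqref{eq:upper} and $w(f)\geq2$, we conclude that
\[
\kappa-\kappa'\leq(64w(f)+9)\delta\leq70w(f)\delta.
\]
Exchanging the two states proves the theorem for trivial $\chi$.

\emph{Canceling $\chi$.} For general $\chi$, put $\delta_\chi=\delta(\chi\otimes\psi_M,\chi\otimes\psi_{M'})$. Replace the $\ell$ factors $\psi_M$ in $\chi\otimes\psi_M^{\otimes\ell}$ by $\psi_{M'}$ one at a time. All intermediate states are stabilizer states, so parts 1 and 2 of Lemma~\ref{lem:dist} give
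\[
\delta(\psi_M^{\otimes\ell},\psi_{M'}^{\otimes\ell})\leq\ell\delta_\chi+\log\dim\chi.
\]
These tensor powers have the form~\eqref{eq:perfect}, for direct sums of $\ell$ copies of $M$ and of $M'$. The case already proved gives $\ell|\kappa-\kappa'|\leq70w(f)(\ell\delta_\chi+\log\dim\chi)$. Divide by $\ell$ and let $\ell\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof_main}

Write $\cong$ for equivalence under local unitaries.

\begin{lemma}[Reduction to code states]\label{lem:normal}
Every stabilizer state $\psi$ over $\Fp$ satisfies $\psi^{\otimes(4n+1)}\cong\ket{\cS(\psi)}^{\otimes2n}\otimes\psi$ for all $n$.
\end{lemma}

\begin{proof}
\emph{Conjugation.} Choose $\lambda,\mu\in\Fp$ with $\lambda^2+\mu^2=-1$. Let $c(x,\xi)=(x,-\xi)$. This map changes the sign of the symplectic form and sends $S$ to the stabilizer group $cS$ of $\overline\psi$. On $G_i\oplus G_i$, the map
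\[
(u,v)\mapsto\big(c(\lambda u+\mu v),\ c(-\mu u+\lambda v)\big)
\]
is therefore symplectic. Applied by all parties, it sends $S\oplus S$ to $cS\oplus cS$. Hence $\psi^{\otimes2}\cong\overline\psi^{\otimes2}$, and $\psi^{\otimes4n}\cong(\psi\otimes\overline\psi)^{\otimes2n}$.

\emph{Removing the phases.} Regarded as a matrix, $\psi\otimes\overline\psi$ is the projector~\eqref{eq:proj}. Let party $i$ map the orthonormal basis $W_z/\sqrt{d_i}$ to the basis $\ket z$, $z\in G_i$. The result is proportional to $\sum_{s\in S}\epsilon(s)\ket{s_1,\ldots,s_4}$. Now let party $i$ apply $W_{s_i}$, controlled by $s_i$, to its part of one more copy of $\psi$. This produces
\[
\sum_{s\in S}\ket{s_1,\ldots,s_4}\otimes\epsilon(s)W_s\ket\psi\ \propto\ \ket{\cS(\psi)}\otimes\ket\psi.
\]
The extra copy is returned unchanged and can be used for all $2n$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
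\emph{Achievability.} Decompose each configuration into indecomposables and put
\[
\Psi_n^\circ=\bigotimes_Y\ket Y^{\otimes\lfloor nm_Y(\Psi)/2\rfloor}.
\]
By Lemma~\ref{lem:normal}, $\Psi_n$ and $\Psi_n^\circ$ are related by local unitaries after each is tensored with a stabilizer state of bounded dimension, which absorbs the rounding. The same holds for $\Phi$. If the multiplicities agree, then $\Psi_n^\circ=\Phi_n^\circ$. This proves part 1 and gives $\Psi\approx\Phi$.

\emph{Discrete multiplicities.} For the converse, suppose that $\delta(\Psi_n,\Phi_n)=o(n)$ along a subsequence. Dividing the bound of Theorem~\ref{thm:path} by $n$ gives
\[
\sum_Y\big(m_Y(\Psi)-m_Y(\Phi)\big)\dim\Hom(X,Y)=0
\]
for every path quadruple $X$. By part 2 of Proposition~\ref{prop:GP}, $m_Y(\Psi)=m_Y(\Phi)$ for every discrete $Y$.

\emph{Cross-ratio multiplicities.} It follows that $\Psi_n^\circ=\chi_n\otimes\psi_{M_n}$ and $\Phi_n^\circ=\chi_n\otimes\psi_{M'_n}$, where the same stabilizer state $\chi_n$ collects the discrete factors, and $M_n$ and $M_n'$ are direct sums of companion matrices. Parts 1 and 2 of Lemma~\ref{lem:dist} give
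\[
\delta(\Psi_n^\circ,\Phi_n^\circ)\leq\delta(\Psi_n,\Phi_n)+O(1)=o(n)
\]
along the subsequence. Let $m_{g,j}$ denote the multiplicity of the indecomposable associated with $g^j$. Then
\[
\dim\ker g(M_n)^e=\frac n2\deg g\sum_j\min(e,j)\,m_{g,j}(\Psi)+O(1),
\]
and likewise for $M_n'$ and $\Phi$. Apply Theorem~\ref{thm:cross} with $f$ the lift of $g^e$ to coefficients in $\{0,\ldots,p-1\}$. It shows that the sums $\sum_j\min(e,j)m_{g,j}$ agree for $\Psi$ and $\Phi$ for every $e\geq0$. Their second difference at $e$ is $-m_{g,e}$, so all multiplicities agree.

\emph{Converse.} Thus, if some multiplicity differs, then $\liminf_n\delta(\Psi_n,\Phi_n)/n>0$. When the one-party entropies agree, the local dimensions of $\Psi_n$ and $\Phi_n$ have bounded ratios, and Theorem~\ref{thm:sep} gives part 2. In particular $\Psi\not\approx\Phi$.

Finally, suppose that the entropies differ, say with party $i$ having larger entropy in $\Phi$. Let $d_i$ and $d_i'$ be its dimensions in $\Psi_n$ and $\Phi_n$. Every product Kraus operator maps $\chi\otimes\Psi_n$ to a vector of Schmidt rank at most $d_i\dim\chi$ across party $i$. Since $\Phi_n$ has $d_i'$ equal Schmidt coefficients, the fidelity is at most $d_i\dim\chi/d_i'$. This tends to $0$ when $\log\dim\chi=o(n)$, so again $\Psi\not\approx\Phi$.
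\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:main} decides which conversions between four-party stabilizer states over a fixed prime field are reversible. Three questions remain.

\emph{Irreversible rates.} When the one-party entropies agree and the multiplicities differ, the conversion rate is strictly below $1$ in both directions. Indeed, a small shortfall of copies could be supplied by the assisting state in part 2 of the theorem. We do not determine the optimal rates, and we have not optimized the constants in Theorems~\ref{thm:path} and~\ref{thm:cross}.

\emph{More parties.} Lemma~\ref{lem:normal} holds for any number of parties, so isomorphic configurations always give equivalent states. The converse eventually fails. There are $27$-qubit stabilizer states that are related by single-qubit unitaries but not by single-qubit Clifford unitaries~\cite{Ji}. With one qubit per party their configurations are not isomorphic, because every invertible map of $\F_2^2$ is symplectic. The first number of parties for which the configuration is not an asymptotic invariant of qubit stabilizer states thus lies between $5$ and $27$.

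\emph{Different primes.} Bell pairs and GHZ states of different local dimensions are equivalent at the rate given by their entropies~\cite{BPRST}. The states~\eqref{eq:perfect} are not: Theorems~\ref{thm:sep} and~\ref{thm:cross}, with the constant polynomial $f=p$, separate those over $\Fp$ from those over any other prime field. We do not know which of the discrete code states retain the prime.

\end{document}
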